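\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\HGC}{\mathrm{HGC}}

\begin{document}
\title{Hairy trees and the exponential growth of Vassiliev invariants of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vassiliev invariants are enumerated by the top cohomology of hairy graph complexes, to which one must add the link relations if the strands are closed. We show that the number of Vassiliev invariants of closed links with three or more components grows at least exponentially with the order. To a generic three-component link we attach a conjugacy class in a Lie algebra of hairy trees. We put this class into a normal form, and show that the coefficients of the normal form become finite type concordance invariants after clearing denominators of linear degree.
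\end{abstract}

\maketitle

\section{Introduction}
The hairy graph complexes $\HGC_{m,n}$ are spanned by connected graphs with external legs. Khoroshkin, Willwacher and \v Zivkovi\'c \cite{KWZ} pose the problem of computing their cohomology. Its oldest instance is the top degree of $\HGC_{1,3}$, that is, the space of unitrivalent graphs modulo the AS and IHX relations. This space enumerates the primitive Vassiliev invariants of knots \cite{Ko,BN1}. Graphs with hairs of $k$ colors play the same role for string links with $k$ strands. For closed links one takes possibly disconnected colored graphs and imposes, in addition, the \emph{link relations} \cite{BGRT}. Not even the rough size of these spaces is known.

\smallskip
{\bf Open Problem:} Determine how fast the number of Vassiliev invariants of knots and links grows with the order.
\smallskip

Let us recall what is known, referring to \cite{CDM} for a survey. For knots the published lower bounds have the form $e^{c\sqrt n}$. They are due to Kontsevich and to Dasbach \cite{Da}, and come from the Lie algebras $\mathfrak{gl}_N$. The upper bound of Stoimenow and Zagier \cite{Za} is factorial. For string links with at least two strands, Milnor's invariants give an exponential lower bound at once. This argument breaks down when the strands are closed. Milnor's higher invariants then acquire an indeterminacy, and the link relations kill every single tree with more than two hairs. We know of no published lower bound for closed links, with a fixed number of components, that is better than $e^{c\sqrt n}$.

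Denote by $\V_n(k)$ the space of rational Vassiliev invariants of order at most $n$ of oriented links in $S^3$ with $k$ numbered components. Our main result is the following.

\begin{thm}\label{thm:main}
For every $k\geq 3$ and all sufficiently large $n$,
\[
\dim \V_n(k)\geq 2^{n/15}/n^2 .
\]
The bound holds already for the subspace of concordance invariants.
\end{thm}

Finite type concordance invariants factor through the tree part of the Kontsevich integral \cite{HM}, so there are at most exponentially many of them. For these invariants Theorem \ref{thm:main} therefore settles the growth type. In terms of graphs we obtain:

\begin{cor}\label{cor:graphs}
For $k\geq3$ and large $n$, the space of unitrivalent graphs of degree $n$ with hairs of $k$ colors, modulo the AS, IHX and link relations, has dimension at least $2^{n/15}/n^3$.
\end{cor}

The invariants that we construct also solve a classification problem. By the \emph{nilpotent type} of a link we mean the Malcev Lie algebra of its group, together with the conjugacy class of each meridian--longitude pair.

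\begin{thm}\label{thm:class}
There is a non-zero finite type invariant $J$ of three-component links with the following property. Two links on which $J$ does not vanish have the same nilpotent type if and only if they have the same linking numbers, the same value of $J$, and the same values of the finite type invariants $I_{d,\xi}$ defined in \eqref{equ:Idef} below.
\end{thm}

\medskip
{\bf The monodromy and its normal form.} Suppose that the third component of a link has non-zero linking numbers $p$ and $q$ with the other two. From the point of view of rational nilpotent quotients, the link then looks like a closed two-strand string link together with its axis. In particular it has a monodromy $\Delta$. This is an element of the Lie algebra $\fs$ of trivalent trees with hairs of two colors, and it is well defined up to conjugation.

The Lie algebra $\fs$ grows exponentially, so a dimension count gives exponentially many rational functions that are invariant under conjugation. The count does not bound their degrees. It involves inverting matrices of exponential size, and would not give finite type invariants of useful order. Two facts remove this difficulty.
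\begin{itemize}
\item The lowest graded piece of $\fs$ is spanned by a single tree $\sigma$. Hence $\Delta=s\sigma+\cdots$ for a number $s$, and the matrices to be inverted are $s$ times constant matrices.
\item The centralizer of $\sigma$ is $\Q\sigma$. Hence no gauge freedom remains once the image of $\ad_\sigma$ has been removed.
\end{itemize}
It follows that the degree $d$ part of the normal form of $\Delta$ has only powers of $p$, $q$ and $s$ in its denominators, with exponents linear in $d$.

The closest earlier work is that of Mellor and Thurston \cite{MT} and of Lin \cite{Li2}. They obtain finite type link \emph{homotopy} invariants as polynomials in the Milnor numbers of a string link that depend only on its closure. We use the same principle. For a fixed number of components there are only finitely many Milnor homotopy invariants, so their setting does not address the growth problem. The normal form procedure is the usual one of Poincar\'e and Birkhoff.

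We should say plainly what is not achieved. Our results give nothing new for knots or for two-component links (see section \ref{sec:two}), and nothing about the hairy graph cohomology below the top degree. We have not tried to optimize the constant $15$.

\subsection*{Structure of the paper}
Section \ref{sec:background} collects the facts we take from the literature. In section \ref{sec:monodromy} we construct the monodromy and bound the denominators of its coefficients. In section \ref{sec:normal} we compute the centralizer of $\sigma$ and derive the normal form. The theorems are proved in section \ref{sec:invariants}.

\section{Background and definitions}\label{sec:background}

\subsection{Basic notation}
We work over $\Q$. Free Lie algebras are completed with respect to the degree, in which the generators have degree one, and all ideals, derivations and automorphisms are closed or continuous. A subscript $d$ denotes the homogeneous component of degree $d$. Two elements of a pronilpotent Lie algebra are \emph{conjugate} if they differ by $e^{\ad_u}$ for some element $u$ of that Lie algebra. We use that in a free Lie algebra the centralizer of a generator consists of its multiples.

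\subsection{Vassiliev invariants of links and string links}
Links and string links are oriented, and their components are numbered. A product of invariants of orders at most $m$ and $n$ has order at most $m+n$. Every singular link is the closure of a singular string link. Hence a string link invariant of order at most $n$ that depends only on the closure defines an element of $\V_n(k)$.

By Kontsevich's theorem, $\V_n(k)/\V_{n-1}(k)$ is the space of degree $n$ weight systems on $k$ circles that satisfy the one-term relation. The space of all weight systems on $k$ circles is dual to the space of graphs in Corollary \ref{cor:graphs}, see \cite{BGRT}. Weight systems on $k$ circles form a subalgebra of those on $k$ intervals. The latter form a connected graded commutative Hopf algebra, and hence an integral domain.

\subsection{Longitudes}\label{sec:longitudes}
Let $T$ be a string link with three strands. By Stallings' theorem \cite{St}, the Malcev Lie algebra of its complement is the free Lie algebra $\fl$ on the logarithms $x,y,z$ of the three bottom meridians. Let $\lambda_1,\lambda_2,\lambda_3\in\fl$ be the logarithms of the zero-framed longitudes. With $a=\lk_{12}$, $p=\lk_{13}$ and $q=\lk_{23}$ we have
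\[
\lambda_1=ay+pz+\cdots,\qquad \lambda_2=ax+qz+\cdots,\qquad \lambda_3=px+qy+\cdots .
\]
We use the following facts.
\begin{enumerate}
\item The degree $j$ coefficients of the Magnus expansions of the longitudes, that is, Milnor's invariants of length $j+1$, have order at most $j$ \cite{BN2,Li1,HM}. Passing to exponential coordinates and taking logarithms preserves this property. So the degree $j$ coefficients of the $\lambda_i$ have order at most $j$.
\item The Malcev Lie algebra of the group of the closure of $T$ is
\[
\fg=\fl\big/\big([x,\lambda_1],[y,\lambda_2],[z,\lambda_3]\big).
\]
The third relation follows from the other two, because the product of the top meridians equals the product of the bottom meridians \cite{Mi,HL}.
\item Concordant links have the same nilpotent type \cite{St,Ca}.
\end{enumerate}

\subsection{Special derivations and hairy trees}\label{sec:special}
Let $\ff$ be the free Lie algebra on $X,Y$. A derivation $\delta$ of $\ff$ is \emph{tangential} if $\delta X=[X,u]$ and $\delta Y=[Y,v]$ for some $u,v\in\ff$. It has degree $d$ if we can take $u,v\in\ff_d$. It is \emph{special} if moreover $\delta(X+Y)=0$. An automorphism is tangential if it sends $X$ and $Y$ to conjugates of themselves, and special if it also fixes $X+Y$. Tangential and special automorphisms form prounipotent groups, whose Lie algebras consist of the tangential and special derivations \cite{Dr,AT}.

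The special derivations of degree one are the multiples of $\ad_{X+Y}$, which commutes with every special derivation. Let $\fs=\prod_{d\geq2}\fs_d$ be the Lie algebra of special derivations of degree at least two. The map $(u,v)\mapsto[X,u]+[Y,v]$ from $\ff_d\oplus\ff_d$ to $\ff_{d+1}$ is onto, and for $d\geq 2$ its kernel is $\fs_d$. Witt's formula gives
\begin{equation}\label{equ:dims}
\dim\fs_d=2\dim\ff_d-\dim\ff_{d+1}=\frac{2^{d+1}}{d(d+1)}+O(2^{d/2}).
\end{equation}
The spaces $\ff_2,\ff_3,\ff_4,\ff_5$ have dimensions $1,2,3,6$. So $\fs_2=\fs_4=0$, and $\fs_3$ is spanned by a single derivation $\sigma$. We may take
\[
\sigma X=[X,B],\quad \sigma Y=-[Y,A],\qquad\text{where } A=[X,[X,Y]],\quad B=[Y,[X,Y]].
\]
Graphically, $\fs_d$ is the space of trivalent trees with $d+1$ hairs of two colors, modulo AS and IHX. It is the tree part of the cohomology of the internally connected graphs with two external vertices \cite{SW}. (The case of one external vertex is the complex studied in \cite{KWZ}.) The tree $\sigma$ is the one obtained from the tetrahedron by deleting one edge together with its two endpoints.

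A string link $U$ with two strands has an Artin automorphism $\varphi_U$ of $\ff$. It is tangential and fixes $\log(e^Xe^Y)$, and stacking string links corresponds to composing automorphisms. We need the following realization theorem.

\begin{thm}[Habegger--Lin \cite{HL}, see also \cite{HM}]\label{thm:HL}
Let $d\geq 2$. The elements $\eta\in\fs_d$ such that $\log\varphi_U=\eta+(\text{terms of higher degree})$ for some string link $U$ span $\fs_d$.
\end{thm}

\section{The monodromy of a link}\label{sec:monodromy}
In this section $T$ is a three-strand string link with $pq\neq0$, and $L$ is its closure. Put $X=px$ and $Y=qy$, so that $\ff$ is the free Lie algebra on $x$ and $y$. Write
\[
\lambda_1=pz+\mu_1,\qquad \lambda_2=qz+\mu_2,\qquad \lambda_3=\mu_3 .
\]
Every Lie word occurring in one of the $\mu_i$ contains a letter $x$ or $y$.

\begin{lemma}\label{lem:semi}
There is a tangential derivation $D$ of $\ff$ such that $\fg=\ff\rtimes\Q z$, with $\ad_z=D$ on $\ff$. The element $\lambda_3$ lies in $\ff$, and $D\lambda_3=0$.
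\end{lemma}
\begin{proof}
For a derivation $D=D_1+D_2+\cdots$ of $\ff$, where $D_i$ raises the degree by $i$, let $\pi_D\colon\fl\to\ff\rtimes_D\Q z$ be the map that is the identity on generators. It kills $[x,\lambda_1]$ and $[y,\lambda_2]$ if and only if
\begin{equation}\label{equ:rec}
Dx=p^{-1}[x,\pi_D(\mu_1)],\qquad Dy=q^{-1}[y,\pi_D(\mu_2)].
\end{equation}
The degree $n$ part of $\pi_D(\mu_i)$ involves only $D_1,\dots,D_{n-1}$. So \eqref{equ:rec} determines $D_n$ recursively, and has a unique solution $D$, which is tangential. We obtain a map $\fg\to\ff\rtimes_D\Q z$.

The quadratic parts of the two relations express $[z,x]$ and $[z,y]$ as multiples of $[x,y]$. Hence the natural linear map $\ff\oplus\Q z\to\fg$ is onto on the associated graded spaces, and therefore onto. Its composite with $\fg\to\ff\rtimes_D\Q z$ is the identity, so both maps are bijective. The last statement is the relation $[z,\lambda_3]=0$.
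\end{proof}

From now on we regard $\lambda_3$ as an element of $\ff$. It has the form $X+Y+w_2+w_3+\cdots$, with $w_j\in\ff_j$.

\begin{lemma}\label{lem:g}
There is a tangential automorphism $g$ with $g(X+Y)=\lambda_3$. It can be chosen so that the coefficients of the degree $j$ part of $\log g$ are universal polynomials in the coefficients of $\lambda_3$. These polynomials are homogeneous of weight $j$, if $w_{i+1}$ is given weight $i$.
\end{lemma}
\begin{proof}
The map $\delta\mapsto\delta(X+Y)$ from tangential derivations of degree $j$ to $\ff_{j+1}$ is onto. Fix a linear section for every $j$. Suppose that $g(X+Y)$ agrees with $\lambda_3$ up to degree $j$. Apply the section to the discrepancy in degree $j+1$, and multiply $g$ by the exponential of the result. All these operations respect the weights.
\end{proof}

The derivation $g^{-1}Dg$ is tangential and kills $X+Y$, so it is special. Its degree one part is read off from \eqref{equ:rec}, and we can write
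\begin{equation}\label{equ:Delta}
g^{-1}Dg=-\frac{a}{pq}\ad_{X+Y}+\Delta,\qquad \Delta=s\sigma+\Delta_5+\Delta_6+\cdots\in\fs .
\end{equation}
We call $\Delta$ the \emph{monodromy}.

\begin{prop}\label{prop:inv}
The orbit of $\Delta$ under the adjoint action of $\exp\fs$ depends only on the nilpotent type of $L$. It may be computed from any representatives in $\fg$ of the three meridian--longitude pairs, and with any choice of $g$. In particular, $s$ is an invariant of $L$.
\end{prop}
\begin{proof}
The nilpotent type determines $p$ and $q$, and also the ideal $\ff$, which is the kernel of the character $\fg\to\Q$ given by $x,y\mapsto0$, $z\mapsto 1$. Consider a second set of representatives, denoted by primes. After conjugating all of them by one element, we may assume that $z'=z$ and $\lambda_3'=\lambda_3$.

The element $x'$ is conjugate to $x$ in $\fg$. Since $p\neq0$, we have $\exp\fg=\exp\ff\cdot\exp(\Q\lambda_1)$, and $\lambda_1$ commutes with $x$. So $x'$ is conjugate to $x$ in $\ff$. The same holds for $y'$ and $y$, using $\lambda_2$. In particular $x',y'$ generate $\ff$ freely.

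The two constructions therefore produce two pairs of free generators of $\ff$, namely $(gX,gY)$ and its primed version. These pairs are termwise conjugate, and both have sum $\lambda_3$. So they differ by a special automorphism. The two versions of \eqref{equ:Delta} express the same derivation $\ad_z$ in these two pairs of generators, and hence are conjugate under that automorphism. Since $\ad_{X+Y}$ is central, the claim follows.
\end{proof}

\subsection{Denominators}
Consider functions $f$ on the set of three-strand string links with $pq\neq0$. Let $F_w$ be the space of those $f$ for which $(pq)^wf$ is the restriction of a string link invariant of order at most $2w$. Linking numbers have order one. Hence
\[
F_w\subset F_{w+1},\qquad F_wF_{w'}\subset F_{w+w'},\qquad p^{-1},q^{-1}\in F_1 .
\]

\begin{prop}\label{prop:den}
The coefficients of the degree $j$ part of $\Delta$ lie in $F_{3j}$.
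\end{prop}
\begin{proof}
Expand $\pi_D(\mu_i)$ in Lie words in $x,y$. We claim that each coefficient in degree $n$ is a sum of terms $N/p^\alpha q^\beta$, where, for some $1\leq m\leq n$ depending on the term,
\[
\alpha+\beta=m-1\qquad\text{and}\qquad N\text{ has order at most }n+m-1 .
\]
We use induction on $n$. Consider a word of length $j$ in $\mu_i$ with $e<j$ letters $z$. Its coefficient has order at most $j$. Its image under $\pi_D$ is a sum of terms in which derivations $D_{n_1},\dots,D_{n_e}$ are applied, and such a term has degree $n=j-e+\sum n_l$. By \eqref{equ:rec} and the induction hypothesis, $D_{n_l}$ contributes a denominator of degree $m_l\leq n_l$ and a numerator of order at most $n_l+m_l-1$. Put $m=1+\sum m_l$. Then $m\leq 1+\sum n_l\leq n$, the total denominator has degree $m-1$, and the total numerator has order at most
\[
j+\sum(n_l+m_l-1)=n+m-1 .
\]
This proves the claim.

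Passing from $x,y$ to $X,Y$ divides each coefficient by a monomial of degree $n$ in $p,q$. Each term then has a denominator of degree $n+m-1\leq 2n-1$, and a numerator of order at most that degree. So it lies in $F_{2n-1}$. Consequently the coefficients of $D_j$ lie in $F_{2j}$, and those of $w_{j+1}$ lie in $F_{2j+1}$. Both spaces are contained in $F_{3j}$ for $j\geq1$.

By Lemma \ref{lem:g}, the degree $j$ part of $g^{-1}Dg$ is a polynomial of weight $j$ in these coefficients, if $D_i$ and $w_{i+1}$ are given weight $i$. The proposition follows.
\end{proof}

\section{The normal form}\label{sec:normal}

\subsection{The centralizer of $\sigma$}
\begin{prop}\label{prop:cent}
The map $\ad_\sigma\colon\fs_d\to\fs_{d+3}$ is injective for $d\geq5$.
\end{prop}

For $f\in\ff$ let $\partial_f$ be the derivation with $\partial_fX=0$ and $\partial_fY=[Y,f]$. Then $[\partial_f,\partial_h]=\partial_{\{f,h\}}$, where
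\[
\{f,h\}=[f,h]+\partial_fh-\partial_hf
\]
is the Ihara bracket. It is homogeneous in $X$ and in $Y$ separately. We deduce Proposition \ref{prop:cent} from the following lemma.

\begin{lemma}\label{lem:cent}
Let $f\neq0$ be a Lie polynomial of degree $N\geq1$ in $X$ and $r\geq 1$ in $Y$. If $\{A,f\}=0$, then $f$ is a multiple of $A$.
\end{lemma}
\begin{proof}
We use the encoding of words by polynomials that is standard for depth-graded multiple zeta values, see \cite{Br}:
\[
X^{a_0}YX^{a_1}Y\cdots YX^{a_r}\longleftrightarrow y_0^{a_0}y_1^{a_1}\cdots y_r^{a_r}.
\]
The element $\ad_X^jY$ corresponds to $(y_0-y_1)^j$. Since $f$ is a Lie polynomial in such elements, it corresponds to a homogeneous polynomial of degree $N$ in the differences $u_i=y_{i-1}-y_i$. In particular it is translation invariant.

Write $f(\hat y_i)$ for $f$ evaluated on $y_0,\dots,y_{r+1}$ with $y_i$ omitted. The three terms of $\{A,f\}$ are
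\begin{align*}
[A,f]&=(y_0-y_1)^2f(\hat y_0)-(y_r-y_{r+1})^2f(\hat y_{r+1}),\\
\partial_Af&=\sum_{i=1}^r\big((y_i-y_{i+1})^2-(y_i-y_{i-1})^2\big)f(\hat y_i),\\
\partial_fA&=(y_0-y_{r+1})^2\big(f(\hat y_0)-f(\hat y_{r+1})\big).
\end{align*}
Hence $\{A,f\}=\Phi(f)$, where, with indices taken modulo $r+2$,
\[
\Phi(f)=\sum_{i=0}^{r+1}\big((y_i-y_{i+1})^2-(y_i-y_{i-1})^2\big)f(\hat y_i).
\]
This formula defines $\Phi$ on all polynomials in $y_0,\dots,y_r$.

We expand in powers of $y_0$. The term $i=0$ has degree at most one in $y_0$, and only the terms $i=1$ and $i=r+1$ raise the degree in $y_0$. Suppose that a polynomial $h$ has degree $M$ in $y_0$, with leading coefficient $h_M(y_1,\dots,y_r)$. Then
\begin{equation}\label{equ:lead}
\Phi(h)=\big(h_M(y_1,\dots,y_r)-h_M(y_2,\dots,y_{r+1})\big)y_0^{M+2}+(\text{lower powers of }y_0).
\end{equation}
The displayed coefficient vanishes only if $h_M$ is constant.

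Since $\Phi(f)=0$, we may therefore scale $f$ so that $f=y_0^N+\ell(y_1,\dots,y_r)\,y_0^{N-1}+\cdots$, with $\ell$ linear. The coefficient of $y_0^{N+1}$ in $\Phi(f)$ is
\[
2y_1-2y_{r+1}+\ell(y_1,\dots,y_r)-\ell(y_2,\dots,y_{r+1}).
\]
Its vanishing forces $\ell=-2(y_1+\dots+y_r)$, and translation invariance then gives $N=2r$. For $r=1$ this says that $f=A$.

Suppose now that $r\geq2$. Put $f_0=\prod_{j=1}^r(y_0-y_j)^2$ and $P=\prod_{j=1}^{r+1}(y_0-y_j)^2$. For $i\geq1$ we have $f_0(\hat y_i)=P/(y_0-y_i)^2$. So, up to the term $i=0$,
\[
\Phi(f_0)=P\sum_{i=1}^r(y_i-y_{i+1})^2\left(\frac1{(y_0-y_i)^2}-\frac1{(y_0-y_{i+1})^2}\right).
\]
Thus $\Phi(f_0)$ has degree $2r-1\geq3$ in $y_0$, with leading coefficient $2\sum_{i=1}^r(y_i-y_{i+1})^3$.

The polynomial $h=f-f_0$ satisfies $\Phi(h)=-\Phi(f_0)\neq0$. It is homogeneous of degree $2r$, and its degree $M$ in $y_0$ is less than $2r$. So $h_M$ is not constant. By \eqref{equ:lead} we get $M=2r-3$ and
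\begin{equation}\label{equ:cubes}
h_M(y_1,\dots,y_r)-h_M(y_2,\dots,y_{r+1})=-2\sum_{i=1}^r(y_i-y_{i+1})^3 .
\end{equation}

If $r\geq3$, consider the $r$-periodic sequence with period $(0,1,2,0,\dots,0)$, and add up \eqref{equ:cubes} over its $r$ shifts. The left-hand sides telescope to zero, while each right-hand side equals $-12$. This is a contradiction.

If $r=2$, then $M=1$. So $f$ is the sum of $u_1^2(u_1+u_2)^2$ and terms of degree at most one in $u_1$. The coefficient of $u_1^2u_2^2$ in $f$ is therefore $1$. But $f$ is a linear combination of brackets $[\ad_X^iY,\ad_X^jY]$, and so is antisymmetric in $u_1$ and $u_2$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cent}]
A tangential derivation $\delta$ of degree at least two, given by $(u,v)$, can be written uniquely as an inner derivation plus some $\partial_f$. Namely, $\delta=-\ad_u+\partial_{v-u}$. Inner derivations form an ideal, so $\delta\mapsto v-u$ takes commutators to Ihara brackets. This map is injective on $\fs$, because no non-zero element of degree at least two commutes with $X+Y$. It sends $\sigma$ to $-(A+B)$, whose part of lowest degree in $Y$ is $-A$.

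Suppose that $0\neq\delta\in\fs_d$ commutes with $\sigma$. Let $f$ be the non-zero part of $v-u$ of lowest degree in $Y$. Then $\{A,f\}=0$, and Lemma \ref{lem:cent} gives $d=3$.
\end{proof}

\subsection{Conjugacy classes}
For each $d\geq5$ fix a complement $C_d$ of $[\sigma,\fs_{d-3}]$ in $\fs_d$. By \eqref{equ:dims} and Proposition \ref{prop:cent},
\begin{equation}\label{equ:dimC}
\dim C_d\sim\frac74\cdot\frac{2^d}{d^2}\qquad(d\to\infty).
\end{equation}

\begin{prop}\label{prop:normal}
Let $\Delta=s\sigma+\Delta_5+\Delta_6+\cdots\in\fs$ with $s\neq0$.
\begin{enumerate}
\item The orbit of $\Delta$ under $\exp\fs$ contains exactly one element of the form $s\sigma+\sum_{d\geq5}c_d$ with $c_d\in C_d$.
\item The component $c_d$ is the projection of $\Delta_d$ to $C_d$, plus a function of $s$ and the $\Delta_i$ with $i<d$.
\item Let $e_d=\lfloor(d-3)/2\rfloor$. Then $s^{e_d}c_d$ is a polynomial in $s$ and the coefficients of the $\Delta_i$, and it is divisible by $s$. It is homogeneous of weight $d+3e_d$, if $s$ has weight $3$ and $\Delta_i$ has weight $i$.
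\end{enumerate}
\end{prop}
\begin{proof}
Suppose that the components of degree less than $d$ are already in normal form. Write the component of degree $d$ as $c_d+[\sigma,u]$, where $c_d\in C_d$ and $u\in\fs_{d-3}$ depend linearly on it. Applying $\Ad(e^{u/s})$ removes the term $[\sigma,u]$ and does not change the lower components. This proves existence and (2). It also shows that $c_d$ is a polynomial in $s^{\pm1}$ and the coefficients of the $\Delta_i$.

For uniqueness, let $\nu$ and $\nu'=\Ad(e^u)\nu$ both be in normal form. The elements $e^{t\nu}$, $t\in\Q$, fix $\nu$. Multiplying $e^u$ on the right by one of them, we may assume that $u_3=0$. If $u\neq0$, let $u_m$ be its lowest component, so that $m\geq5$. The component of $\nu'-\nu$ in degree $m+3$ is $s[u_m,\sigma]$, which is non-zero by Proposition \ref{prop:cent}. But it lies both in $C_{m+3}$ and in $[\sigma,\fs_m]$, a contradiction. So $u=0$ and $\nu'=\nu$.

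The construction commutes with multiplying $\Delta$ by a non-zero scalar, and it respects the grading. So every monomial of $c_d$ is a product of $s^{1-m}$ and of coefficients of $\Delta_{d_1},\dots,\Delta_{d_m}$, with $\sum(d_l-3)=d-3$. Since all $d_l\geq5$, we have $m\leq e_d$. This proves (3).
\end{proof}

\section{The invariants}\label{sec:invariants}
For $d\geq5$ put $W_d=3(d+3e_d)$. For $\xi\in C_d^*$ and a three-component link $L$, define
\begin{equation}\label{equ:Idef}
I_{d,\xi}(L)=
\begin{cases}
(pq)^{W_d+1}\,s^{e_d}\,\xi(c_d)&\text{if $pq\neq0$ and $s\neq0$,}\\
0&\text{otherwise,}
\end{cases}
\end{equation}
where $c_d$ is taken from the normal form of the monodromy. Similarly, put $J(L)=(pq)^{10}s$ if $pq\neq0$, and $J(L)=0$ otherwise. By Propositions \ref{prop:inv} and \ref{prop:normal}(1), these numbers depend only on the nilpotent type of $L$. In particular they are concordance invariants.

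\begin{prop}\label{prop:order}
The invariant $J$ has order at most $20$, and $I_{d,\xi}$ has order at most $15d-25$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:normal}(3), $s^{e_d}\xi(c_d)$ is a polynomial in the coefficients of $\Delta$ that vanishes for $s=0$. By Proposition \ref{prop:den} it lies in $F_{W_d}$. So on string links with $pq\neq0$, its product with $(pq)^{W_d}$ agrees with a string link invariant $K$ of order at most $2W_d$.

The invariant $pqK$ then agrees with $I_{d,\xi}$ of the closure on \emph{all} string links, since both vanish when $pq=0$. Its order is at most
\[
2W_d+2=6d+18e_d+2\leq15d-25 .
\]
The same argument applies to $J$, because $s\in F_9$.
\end{proof}

\begin{prop}\label{prop:indep}
The invariant $J$ is not zero. For each $d\geq5$ the linear map $\xi\mapsto I_{d,\xi}$ is injective.
\end{prop}
\begin{proof}
For a two-strand string link $U$, let $L(U)$ be its closure, together with the axis as third component. We orient the axis so that $p=q=1$. Choose $x$ and $y$ in the disk bounded by the axis, so that $\lambda_3=\log(e^Xe^Y)$. The exterior of $L(U)$ is obtained from that of $U$ by identifying top and bottom. Conjugation by the meridian of the axis therefore acts on $\ff$ by $\varphi_U^{\epsilon}$, where the sign $\epsilon=\pm1$ depends only on conventions. So $D=\epsilon\log\varphi_U$, and the automorphism $g$ of Lemma \ref{lem:g} does not depend on $U$.

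By Theorem \ref{thm:HL} there is a string link $U_0$ for which $\log\varphi_{U_0}$ begins with a non-zero multiple of $\sigma$. Conjugation by $g$ preserves leading terms. So $s\neq0$, and hence $J\neq 0$, on $L(U_0)$.

Now let $\eta\in\fs_d$ and $U$ be as in Theorem \ref{thm:HL}. By the Baker--Campbell--Hausdorff formula, the monodromies of $L(U_0U)$ and $L(U_0)$ agree in degrees less than $d$, and differ by $\epsilon\eta$ in degree $d$. Proposition \ref{prop:normal}(2) gives
\[
I_{d,\xi}(L(U_0U))-I_{d,\xi}(L(U_0))=\epsilon\,s^{e_d}\,\xi(\bar\eta),
\]
where $\bar\eta$ is the projection of $\eta$ to $C_d$. These projections span $C_d$. So $I_{d,\xi}=0$ implies $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Forgetting components embeds $\V_n(3)$ into $\V_n(k)$ and preserves concordance invariance. So we may take $k=3$. Let $d=\lfloor n/15\rfloor+1$, so that $15d-25\leq n$. By Propositions \ref{prop:order} and \ref{prop:indep}, the space $\V_n(3)$ contains $\dim C_d$ linearly independent concordance invariants. By \eqref{equ:dimC} this number exceeds $2^{n/15}/n^2$ for large $n$, in fact by a factor of more than $100$.
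\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
The algebra of weight systems is an integral domain. Multiplication by the weight system of a linking number therefore shows that $\dim\V_n(k)/\V_{n-1}(k)$ is non-decreasing in $n$. So this dimension is at least $\dim\V_n(k)/(n+1)$, and the estimate in the previous proof gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We have seen that all the listed invariants depend only on the nilpotent type. Conversely, suppose that they agree on $L$ and $L'$, and that $J\neq0$. Then the two links have the same $a,p,q,s$ and the same $c_d$. By Proposition \ref{prop:normal}, their derivations \eqref{equ:Delta} are conjugate under $\exp\fs$. Lemmas \ref{lem:semi} and \ref{lem:g} then give an isomorphism $\fg\to\fg'$ that sends $(z,\lambda_3)$ to $(z',\lambda_3')$, and sends $x$ and $y$ to conjugates of $x'$ and $y'$.

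It remains to treat the first two longitudes. The centralizer of $x$ in $\fg=\ff\oplus\Q\lambda_1$ is spanned by $x$ and $\lambda_1$. So $\lambda_1$ is the only element that commutes with $x$ and has linear part $ay+pz$. The isomorphism therefore sends the pair $(x,\lambda_1)$ to a conjugate of $(x',\lambda_1')$. The same argument applies to $(y,\lambda_2)$.
\end{proof}

\subsection{Remark: Knots and two-component links}\label{sec:two}
Three is the smallest number of components for which the nilpotent type can be used in this way. The Malcev Lie algebra of a knot group is one-dimensional, and that of a two-component link with non-zero linking number is abelian. In neither case does the generic nilpotent type depend on anything beyond the linking number. Whether $\dim\V_n(1)$ and $\dim\V_n(2)$ grow exponentially is left open.

\end{document}
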